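\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\rmap}{\longrightarrow}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\db}{\bar{\partial}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\per}{per}

\begin{document}

\title[Deformations of elliptic brackets]{Deformations of elliptic brackets: the Feigin--Odesskii components}
\author{Claude}
\date{Autonomous unpublished manuscript}

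\begin{abstract}
We compute the first and second Poisson cohomology of the elliptic brackets $q_{n,k}$ of Feigin and Odesskii by integrating their cotangent Lie algebroids. We deduce, for all coprime $0<k<n-1$, that these brackets and the elliptic algebras $Q_{n,k}$ sweep out irreducible components of their respective parameter spaces.
\end{abstract}
\maketitle

\section{Introduction}

Our purpose in this paper is to determine all small deformations of the elliptic Poisson brackets on projective spaces, and of the general members of the families of algebras which quantize them. The main difficulty is that these brackets degenerate along very singular subvarieties, and in general have no open symplectic leaf.

Let $E$ be a complex elliptic curve, and let $V$ be a stable bundle on $E$ of rank $k$ and degree $n$, where $0<k<n-1$ and $\gcd(n,k)=1$. The non-split extensions
\[ 0\rmap \OO\rmap W\rmap V\rmap 0 \]
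are parametrized, up to scale, by a projective space $P\cong\PP^{n-1}$. A non-zero holomorphic $1$-form on $E$ determines a Poisson structure on $P$, called $q_{n,k}$, whose leaves are given by fixing the isomorphism class of $W$ \cite{FO2,Po1}. (For $k=n-1$ the bracket is zero.)

These brackets first arose as semiclassical limits of the quadratic algebras $Q_{n,k}$, which Feigin and Odesskii introduced in 1989 as generalizations of the Sklyanin algebra \cite{FO1}. Both the brackets and the algebras depend on two continuous parameters. The problem of whether these are all the parameters, that is, whether one obtains irreducible components of the spaces of all Poisson structures and of all flat quadratic deformations of the polynomial ring, goes back to their work; see \cite{PS}.

For $n=3$ the positive answer is classical, and for $n=4$ it is part of the classification in dimension three \cite{CL,Py}. Pym and Schedler \cite{PS} established it for $k=1$ and $n$ odd, using their theory of holonomic Poisson manifolds. When $\gcd(n,k+1)=1$ the brackets are log symplectic, and they can be reached from their toric degenerations by the local Torelli theorem of Matviichuk, Pym and Schedler \cite{MPS,Ma}. For arbitrary $n$ and $k$, Hua and Polishchuk \cite{HP3} proved that there are no Poisson vector fields. To our knowledge, the deformation problem has not been solved in any case with $n>4$ in which the open leaf is missing.

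We will solve it for all $n$ and $k$. We show that the second Poisson cohomology of $q_{n,k}$ is isomorphic to $H^1(E,\C)$ for every elliptic curve $E$, that the scheme of Poisson structures on $\PP^{n-1}$ is smooth of dimension $n^2+1$ at $q_{n,k}$, and that every nearby Poisson structure is again of type $q_{n,k}$ (Theorems \ref{coh} and \ref{poisson}). We then prove that the algebras $Q_{n,k}$ are Zariski dense in an irreducible component of the corresponding variety of quadratic algebras (Theorem \ref{algebras}).

The method is related to the work of Crainic and Moerdijk \cite{CM}. They attach to a Lie algebroid $A$ a complex of multiderivations which controls its deformations, and which contains the Poisson complex when $A$ is a cotangent algebroid. We adopt this algebroid viewpoint, and two of their ideas have parallels here. The first is that this complex acts on the De Rham cohomology of $A$ with coefficients, so that inner derivations act trivially. We use the underlying Cartan formula to remove the most singular leaves without changing the cohomology (Theorem \ref{local}). The second is the mechanism behind their rigidity conjecture: after integrating $A$ to a groupoid, the van Est argument \cite{Cra} and averaging reduce the question to $H^1$ and $H^2$ of the $s$-fibers. Our groupoid is not proper, but over the semistable bundles one can average over a reductive group instead. Its general $s$-fiber is essentially the complement of an irreducible hypersurface in $\PP^{n-1}$. This has $H^1=0$, while its $H^2$ embeds in $H^1(E)$, and this accounts for the two parameters.

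The groupoid itself is known from shifted symplectic geometry \cite{HP1,Sa}, and its isotropy Lie algebras were identified in \cite{GM}. We verify directly the little that we need about it. The weight argument in Theorem \ref{local} is modelled on that of Teleman \cite{Te}.

\section{Extensions of bundles and the cotangent algebroid}

In this section we recall the brackets and describe the $s$-fibers of a groupoid which integrates them. We fix $E$, $V$, $n$, $k$ as above and a holomorphic $1$-form $\omega\neq 0$, and we put
\[ c=\gcd(n,k+1). \]
Note that $n/c\geq 2$. Varieties and sheaves are algebraic over $\C$.

\subsection{Sheaves on an elliptic curve}\label{sheaves}
The {\it class} of a coherent sheaf on $E$ is the pair (rank, degree). Torsion sheaves are semistable of slope $+\infty$. We write $\chi((a,b),(a',b'))=ab'-a'b$ for the Euler form. The following facts are standard \cite{At,Tu,HePl,LP,Sch}.

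\begin{enumerate}
\item[(E1)] $\Ext^1(F,F')$ is dual to $\Hom(F',F)$. In particular, Harder--Narasimhan (HN) filtrations split.
\item[(E2)] Semistable sheaves of a primitive class are stable, and are classified by their determinant. They admit a universal family.
\item[(E3)] The semistable bundles of a given slope form an abelian category which is equivalent, also in families, to that of torsion sheaves. For bundles of length $c$ and fixed determinant, the moduli space is $\PP^{c-1}$.
\item[(E4)] The stack of sheaves of a given class is smooth. Those with HN factors $F_1,\ldots,F_l$ of given classes $u_1,\ldots,u_l$ (in order of decreasing slope) form a smooth locally closed stratum, over which the HN filtration exists in families. Its normal space is $\bigoplus_{i<j}\Ext^1(F_i,F_j)$, of dimension $\sum_{i<j}\chi(u_j,u_i)$. The HN polygon is upper semicontinuous. The same statements hold with the determinant fixed.
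\item[(E5)] The stack of extensions of $F'$ by $F$ is smooth, with irreducible fibers, over the stack of pairs $(F,F')$.
\end{enumerate}

\subsection{The brackets}\label{brackets}
For a $(0,1)$-form $\alpha$ on $E$ we write $\int\alpha=\int_E\omega\wedge\alpha$. Let $Y=H^1(E,V^{\vee})$, which we identify with a fixed complement of the $\db$-exact forms. It is dual to $H^0(V)$ by $\langle\phi,s\rangle=\int\phi(s)$. Let $P$ be the space of lines in $Y$, so that its cotangent space at $\phi$ is $\phi^{\perp}\subset H^0(V)$. The extension $W_\phi$ defined by $\phi$ is the smooth bundle $\OO\oplus V$ with the operator
\[ \db_\phi=\begin{pmatrix}\db&\phi\\0&\db\end{pmatrix}. \]
Since $V$ is stable, $H^0(\End V)=\C$, and $H^1(\End V)\cong\C$ by the trace. Hence for $s\in\phi^\perp$ the equation
\begin{equation}\label{N}
\db N=s\otimes\phi+\phi(s)\,\mathrm{id}
\end{equation}
has a smooth solution $N$, unique up to a constant scalar. The bracket $q_{n,k}$ is given by the Massey product
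\begin{equation}\label{pi}
\pi_\phi(s,s')=\int\phi(Ns'),\qquad s,s'\in\phi^\perp
\end{equation}
(see \cite{Po1,HP2}). By Stokes' theorem it does not depend on the form which represents $\phi$. Changing $\omega$ rescales $\pi$. The isomorphism class of $(P,\pi)$ does not depend on $V$, since by (E2) any two choices are translates of each other.

The cotangent algebroid $T^\vee P$ has anchor $\pi^\sharp(s)=\pi(s,-)$ and bracket determined by $[df,dg]=d\{f,g\}$. Its De Rham complex is the Poisson complex of sheaves $(\wedge^*TP,\delta)$, with $\delta X=-L_X\pi$ on vector fields. For $U\subset P$ open, we denote its hypercohomology over $U$ by $H^*_\pi(U)$. Since $H^{i}(P,\wedge^jTP)=0$ for $i>0$, the groups $H^*_\pi(P)$ are computed by global multivector fields. In particular, $H^1_\pi(P)$ is the space of Poisson vector fields.

We represent local vector fields on $P$ by local maps $X:Y\to Y$ which are homogeneous of degree one.

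\begin{lemma}\label{delta}
Let $s,s'\in\phi^\perp$, let $N,N'$ be any corresponding solutions of \eqref{N}, and let $v,v'\in Y$ be the classes of $\phi N$ and $\phi N'$. Then $Ns'-N's$ is holomorphic, and
\begin{equation}\label{deltaX}
(\delta X)_\phi(s,s')=\langle\partial_vX,s'\rangle-\langle\partial_{v'}X,s\rangle-\langle X,Ns'-N's\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Holomorphy is immediate from \eqref{N}. By Euler's identity, the right hand side of \eqref{deltaX} is unchanged if a constant is added to $N$ or $N'$, so we may choose these solutions as we like.

For a $(0,1)$-form $\alpha$ with values in $\End V$ (or in $\OO$), let $G\alpha$ be the unique section such that $\db G\alpha-\alpha$ is a constant scalar multiple of $\bar\omega$ and $\int\tr(G\alpha)\bar\omega=0$. By Stokes' theorem, $\int\tr(G\alpha\cdot\alpha')$ is skew in $\alpha,\alpha'$. Put $N_s=G(s\otimes\phi)+G(\phi(s))$ for all $s\in H^0(V)$. Then
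\[ \Pi_\phi(s,s')=\int\phi(N_ss')=\int\tr\big(G(s\otimes\phi)\cdot s'\otimes\phi\big)+\int G(\phi(s))\,\phi(s') \]
is a quadratic bivector on $Y$ which lifts $\pi$. By skew-symmetry, its derivative in the direction $X$ is $\langle X,N_ss'-N_{s'}s\rangle$. So \eqref{deltaX}, with $N=N_s$ and $N'=N_{s'}$, is the coordinate formula for $-L_X\Pi$.
\end{proof}

\subsection{The $s$-fibers}
Let $W$ be a semistable bundle of rank $k+1$ with $\det W\cong\det V$. Then $\dim H^0(W)=n$. We define the open set
\[ F_W=\{[\sigma]\in\PP H^0(W):\ W/\sigma\OO\ \text{is stable}\}. \]
By (E2), for $[\sigma]\in F_W$ there is a map $g:W\to V$, unique up to scale, which identifies $W/\sigma\OO$ with $V$. The class $\phi$ of the resulting extension is non-zero, so we obtain a map $t:F_W\to P$. Thus $F_W$ is an $s$-fiber, and $t$ is the target map, of the groupoid over $P$ whose arrows are the isomorphisms $W_\phi\to W_{\phi'}$ up to scale.

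The map $g$ identifies $H^0(W)/\C\sigma$ with $\phi^\perp$. Hence $\dot\sigma\mapsto g\dot\sigma$ defines an isomorphism
\[ \Theta:TF_W\rmap t^*T^\vee P. \]
It does not depend on choices, since rescaling $\sigma$ and $g$ by $a$ and $b$ rescales $g\dot\sigma$ by $ab$ and $\phi$ by $(ab)^{-1}$.

\begin{proposition}\label{algebroid}
\begin{enumerate}
\item[(i)] Pull-back by $\Theta$ is a map from the Poisson complex of $P$ to the De Rham complex of $F_W$.
\item[(ii)] For every $\phi\neq0$, the isotropy Lie algebra $\mathfrak g_\phi=\ker\pi^\sharp_\phi$ is isomorphic to $\End(W_\phi)/\C$, by $u\mapsto gu\sigma$.
\item[(iii)] The inclusion $\mathfrak g_\phi\subset T^\vee_\phi P$ is the transpose of the Kodaira--Spencer map. In particular, the map from $P$ to the stack of bundles with determinant $\det V$ is smooth.
\end{enumerate}
\end{proposition}

\begin{proof}
For a smooth endomorphism $u$ of $\OO\oplus V$ we have
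\begin{equation}\label{comm}
u=\begin{pmatrix}a&b\\s&D\end{pmatrix},\qquad
[\db_\phi,u]=\begin{pmatrix}\db a+\phi(s)&\db b+\phi(D-a)\\ \db s&\db D-s\otimes\phi\end{pmatrix}.
\end{equation}
If all entries of $[\db_\phi,u]$ except the upper right one vanish, then $s\in\phi^\perp$ and $N=D-a$ solves \eqref{N}. Note also that the lower left entry of $[u,u']$ is $Ns'-N's$.

(i) Locally on $F_W$, choose $\sigma$, $g$ and a smooth splitting of $g$, all depending holomorphically on the point. Since $H^0(V^\vee)=0$, the splitting has a unique correction for which the extension form $\phi$ lies in $Y$. This gives a holomorphic family of smooth isomorphisms $\gamma:\OO\oplus V\to W$ with $\gamma^{-1}\db_W\gamma=\db_\phi$. The $1$-form $u=\gamma^{-1}d\gamma$ satisfies
\[ du+u\wedge u=0,\qquad [\db_\phi,u]=\begin{pmatrix}0&d\phi\\0&0\end{pmatrix}, \]
and its lower left entry is $s=\Theta$. By \eqref{comm}, $d\phi$ is the class of $\phi N$. Hence $dt=\pi^\sharp\Theta$, which is the assertion for functions. The first equation gives $ds(\xi,\xi')=-(Ns'-N's)$, where $s,N$ and $s',N'$ are the values on tangent vectors $\xi$ and $\xi'$. Therefore $d\langle X(\phi),s\rangle$, evaluated on $(\xi,\xi')$, is the right hand side of \eqref{deltaX}. This is the assertion for vector fields, and (i) follows since both differentials are derivations.

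(ii) An element $s\in\phi^\perp$ lies in $\mathfrak g_\phi$ if and only if the class of $\phi N$ is a multiple of $\phi$, that is, if and only if $\phi N$ is exact for some solution $N$. By \eqref{comm}, this means that $s$ is the lower left entry of some $u\in\End(W_\phi)$. If $s=0$, then $a$ and $D$ are constant scalars, they are equal because $\phi$ is not exact, and $b=0$. So $u$ is a scalar. For two endomorphisms $u,u'$, formula \eqref{deltaX} with $v=v'=0$ gives
\[ \langle X,[s,s']\rangle=-\delta X(s,s')=\langle X,Ns'-N's\rangle, \]
so the brackets agree.

(iii) The Kodaira--Spencer class of $\dot\phi\in Y$ is the matrix with upper right entry $\dot\phi$ and zeros elsewhere. Its Serre pairing with $u$ is $\langle\dot\phi,s\rangle$. Since $\End(W_\phi)/\C$ is dual to $H^1$ of the traceless endomorphisms, the Kodaira--Spencer map is onto.
\end{proof}

\subsection{An explicit description of the brackets}\label{explicit}
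Let $E=\C/(\Z+\tau\Z)$ with $\tau$ in the upper half plane $\mathbb H$, and let $\omega=dz$. Write $e(z)=\exp(2\pi\sqrt{-1}\,z)$ and $q^a=e(a\tau)$. Let $\psi$ be the $1$-periodic function with $\psi(0)=0$ and $\psi(u)=\frac12-u$ on $(0,1)$. For $a,b\in\Z/n$ put
\[ \Sigma(a,b)=\sum_{A\equiv a,\ B\equiv b,\ AB>0}\sgn(A)\,q^{AB/n}. \]
Define a quadratic bivector $\hat\pi_\tau$ in the variables $x_i$, $i\in\Z/n$, by
\begin{equation}\label{formula}
\{x_i,x_j\}=-\Big(\psi\big(\tfrac{j-i}{n}\big)+\psi\big(\tfrac{k(j-i)}{n}\big)\Big)x_ix_j-\sum_{r\in\Z/n}\Sigma(j-i-r,kr)\,x_{j-r}x_{i+r}.
\end{equation}
Series of this kind were related to Massey products by Polishchuk \cite{Po2}. The next proposition identifies the bracket with the semiclassical limit of $Q_{n,k}$ (see subsection \ref{alg}). This identification is asserted in \cite{FO2} and proved for $k=1$ in \cite{HP1}. We include a proof for all $k$.

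\begin{proposition}\label{theta}
For a suitable basis $x_i$ of $H^0(V)$, the bivector $\pi_\tau$ induced on $P$ by $\hat\pi_\tau$ is the bracket \eqref{pi}.
\end{proposition}

\begin{proof}
Take for $V$ the direct image, under $\C/(k\Z+\tau\Z)\to E$, of the line bundle whose sections are the $k$-periodic functions with $s(z+\tau)=e(-nz/k-n\tau/2k)s(z)$. It is semistable of class $(k,n)$, hence stable. Its holomorphic sections are the series
\[ s=\sum_{m\in\Z}s_mf_m,\qquad f_m=e(mz/k+m^2\tau/2nk), \]
where the sequence $s_m$ is $n$-periodic. The dual $V^\vee$ is the direct image of the dual line bundle. The pairing is $\phi(s)=\Av(\phi s)$, where $\Av$ averages over $z\mapsto z+l$, $l\in\Z/k$.

Write $z=x+\tau y$, and choose an even bump function $\beta$ of integral $1$, supported in $|y|<1/2n$. For an $n$-periodic sequence $\xi_p$, the form
\[ \phi=\sum_{p\in\Z}\xi_p\,\beta(y+p/n)f_p^{-1}\,\db y \]
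satisfies $\langle\phi,s\rangle=\sum_{p\in\Z/n}\xi_ps_p$. Assume $s,s'\in\phi^\perp$. The right hand side of \eqref{N} is
\[ \sum_{m,p}s_m\xi_p\,\beta(y+p/n)\,\db y\,\big(\Av(f_m/f_p)+f_m\Av(f_p^{-1}\cdot)\big). \]

We first integrate the terms with $m\neq p$. Put $H(y)=\int_0^y\beta$, and replace $\beta(y+p/n)\db y$ by $H(y+p/n)+\frac12\sgn(m-p)$. The resulting series converges, because
\[ |f_m/f_p|=|q|^{(m-p)(y+p/n+(m-p)/2n)/k}. \]
Insert it in \eqref{pi}, using the indices $p'$ and $m'$ for the outer $\phi$ and for $s'$. Integration over $x$ forces $m+m'=p+p'$. Integration over $y$ unfolds to a sum over quadruples $(m,m',p,p')$ modulo simultaneous translation by $n$, and
\[ \int_{\mathbb R}H(y+p/n)\beta(y+p'/n)\,dy=\tfrac12\sgn(p-p'). \]
The first summand requires $m\equiv p$ modulo $k$. The second requires $m\equiv p'$, and in it we interchange the names $p$ and $p'$. So in both cases $p=m+kA$, $p'=m+B$ and $m'=m+kA+B$, for integers $A,B$. The monomial $s_ms'_{m'}\xi_p\xi_{p'}q^{AB/n}$ then occurs in the two summands with the coefficients
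\[ \tfrac12\big(\sgn(p-p')-\sgn A\big)\ \ (A\neq0),\qquad \tfrac12\big(\sgn(p'-p)-\sgn B\big)\ \ (B\neq 0). \]
The total is $-\sgn A$ if $AB>0$, and zero otherwise.

For the terms with $m=p$, we take the periodic primitive of mean zero. In the first summand, the function to be integrated is $\sum_ps_p\xi_p\beta(y+p/n)$. It has mean zero because $s\in\phi^\perp$, and the integral of its primitive against $\beta(y+p'/n)$ is $\sum_{p\in\Z/n}s_p\xi_p\psi((p-p')/n)$. In the second summand, $f_p\Av(f_p^{-1}\cdot)$ is the projection on the modes congruent to $p$ modulo $k$. On the mode $p'$ the function to be integrated is thus the same sum restricted to $p=p'+kA$. It has period $k$ and mean zero, and one obtains $\sum_{A\in\Z/n}s_p\xi_p\psi(A/n)$. Both expressions are to be multiplied by $s'_{p'}\xi_{p'}$ and summed over $p'\in\Z/n$.

With $x_i=\sum_{m\equiv ki\,(n)}f_m$, so that $x_i(\phi)=\xi_{ki}$, these contributions add up to \eqref{formula}.
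\end{proof}

\section{Poisson cohomology and the topology of the $s$-fibers}

In this section we study $H^*_\pi(P)$. We first remove the unstable bundles, then bound the cohomology of the varieties $F_W$, and finally compare the two.

\subsection{Inner derivations and unstable bundles}
Let $h$ be a section of a Lie algebroid $A$. Its coboundary in the deformation complex is, up to sign, the inner derivation $[h,-]$. This acts on the De Rham complex of $A$ with coefficients in any representation \cite{CM}, by
\begin{equation}\label{Lh}
L_h(\alpha)(a_1,\ldots,a_p)=\nabla_h(\alpha(a_1,\ldots,a_p))-\sum_i\alpha(a_1,\ldots,[h,a_i],\ldots,a_p),
\end{equation}
and $L_h=\delta i_h+i_h\delta$. So the complex is exact whenever $L_h$ is invertible. We apply this to local cohomology.

\begin{lemma}\label{weights}
Let $(M,\pi)$ be a smooth Poisson variety, and let $S\subset M$ be a smooth closed Poisson subvariety of codimension $\ell>0$, with normal bundle $\nu$. Assume that, locally on $S$, there is a section $h$ of $T^\vee M|_S$ with $\pi^\sharp h=0$ and with the following property: for each $x\in S$, the eigenvalues of $\ad h(x)$ are real and non-negative on $\mathfrak g_x$, and positive on the ideal $\nu_x^\vee\subset\mathfrak g_x$. Then $H^*_\pi(M)\cong H^*_\pi(M\setminus S)$.
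\end{lemma}

\begin{proof}
The local cohomology of $\OO_M$ along $S$ is a single sheaf $\mathcal M$, placed in degree $\ell$. It suffices to show that the complex of sheaves $\wedge^*TM\otimes\mathcal M$ is exact. The sheaf $\mathcal M$ is the increasing union of the annihilators of the powers of the ideal of $S$, and the successive quotients are $\mathrm{Sym}^j\nu\otimes\det\nu$, $j\geq0$. Hamiltonian vector fields are tangent to $S$, so they preserve this filtration. The graded pieces of our complex are therefore the De Rham complexes of $A=T^\vee M|_S$ with coefficients in these representations. Here $A$ acts on $\nu^\vee\subset A$ by the bracket.

Since $\pi^\sharp h=0$, the operator \eqref{Lh} is $\OO_S$-linear. Moreover, $[h,-]$ maps $A_x$ into $\mathfrak g_x$, so its eigenvalues on $A_x$ are non-negative. The eigenvalues of $h$ are thus non-positive on $\wedge^*A_x^\vee$ and negative on $\mathrm{Sym}^j\nu_x\otimes\det\nu_x$. Hence $L_h$ is invertible.
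\end{proof}

Let $P^{ss}\subset P$ be the open set where $W_\phi$ is semistable.

\begin{theorem}\label{local}
The restriction map $H^*_\pi(P)\to H^*_\pi(P^{ss})$ is an isomorphism.
\end{theorem}

\begin{proof}
Stratify $P$ by the HN type of $W_\phi$. By (E4), the unstable strata can be removed one at a time, each being closed in what remains. Let $S$ be one of them. Write $W_\phi=\bigoplus W_\mu$ with $W_\mu$ semistable of slope $\mu$, so that
\[ \End(W_\phi)=\bigoplus_{\mu\leq\mu'}\Hom(W_\mu,W_{\mu'}). \]
By (E4) and Proposition \ref{algebroid}, $S$ is smooth and its conormal space is the part $\mu<\mu'$ of this sum, viewed inside $\mathfrak g_\phi$. In particular, $S$ is a Poisson subvariety.

By (E1), the relative HN filtration splits over affine open subsets of $S$. Let $h$ act on $W_\mu$ as multiplication by $\mu$. Then $\ad h$ acts on $\Hom(W_\mu,W_{\mu'})$ by $\mu'-\mu$, and Lemma \ref{weights} applies.
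\end{proof}

When $c=1$, semistable bundles of class $(k+1,n)$ are simple, so $P^{ss}$ is symplectic. We obtain the whole cohomology in this case.

\begin{corollary}
If $\gcd(n,k+1)=1$, then $H^*_\pi(P)$ is the singular cohomology of the open symplectic leaf.
\end{corollary}

\subsection{$H^1$ and $H^2$ of the $s$-fibers}\label{fibers}
Singular (co)homology is taken with complex coefficients. For a smooth variety $Z$, let $H^1_{\mathrm{ext}}(Z)\subset H^1(Z)$ consist of the classes which extend to a smooth compactification. This space is a birational invariant, and it injects under dominant maps. We begin with a general lemma.

\begin{lemma}\label{hyper}
Let $Z\subset\PP^m$ be an irreducible hypersurface, $m\geq2$, and let $Z_1\subset Z$ be a smooth dense open subset. Then $H^1(\PP^m\setminus Z)=0$, and the residue map $H^2(\PP^m\setminus Z)\to H^1(Z_1)$ is injective. If every prime divisor of $Z$ lies under a single prime divisor of the normalization of $Z$, then the image is contained in $H^1_{\mathrm{ext}}(Z_1)$.
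\end{lemma}

\begin{proof}
We have $H^i(\PP^m,\PP^m\setminus Z)=H_{2m-i}(Z)$, and $H_{2m-2}(Z)\to H^2(\PP^m)$ is an isomorphism. Hence $H^1(\PP^m\setminus Z)=0$ and $H^2(\PP^m\setminus Z)=H_{2m-3}(Z)$. The residue is the first map in the exact sequence
\[ 0\rmap H_{2m-3}(Z)\rmap H^1(Z_1)\stackrel{\partial}{\rmap}H_{2m-4}(Z\setminus Z_1). \]
Let $Z'\to Z$ be a projective resolution which is an isomorphism over $Z_1$. The residues of a class $\alpha\in H^1(Z_1)$ along the divisors in $Z'\setminus Z_1$ form a homologically trivial divisor $D$ on $Z'$, whose push-forward is $\partial\alpha$. If $\partial\alpha=0$, the hypothesis implies that $D$ is exceptional over the normalization of $Z$. The classes of exceptional divisors are linearly independent, by the negativity lemma \cite[Lemma 3.39]{KM}. So $D=0$, and $\alpha$ extends to $Z'$.
\end{proof}

Next we describe the least unstable cokernels. Let $\mathcal C$ be the stack of coherent sheaves of class $v=(k,n)$ and determinant $\det V$. There is a unique class $v_1=(k_1,n_1)$ with $\chi(v,v_1)=1$ and $0\leq k_1<k$. Put $v_2=v-v_1$. By (E4), strata of codimension one or two have just two HN factors, and the first has a class $u_1$ of rank less than $k$ with $\chi(v,u_1)=1$ or $2$. Hence there is exactly one stratum of each of these codimensions:
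\begin{itemize}
\item $\mathcal Z_1$, of type $(v_1,v_2)$;
\item $\mathcal Z_2$, of type $(2v_1,v_2-v_1)$ if $2k_1<k$, and of type $(v_1-v_2,2v_2)$ otherwise.
\end{itemize}
By (E1) and (E2), the determinant of the destabilizing subsheaf identifies the points of $\mathcal Z_1$ with those of $J=\Pic^{n_1}(E)$. In particular, $\mathcal Z_1$ is irreducible.

Let $\widetilde{\mathcal Z}$ be the stack of pairs $C_1\subset C$, with $C\in\mathcal C$ and $C_1$ of class $v_1$. It is proper over $\mathcal C$. It is smooth and irreducible by (E5), since the pairs $(C_1,C/C_1)$ in which both terms are stable are dense and are parametrized by $J$. It has no points over the stable locus, and exactly one over each point of $\mathcal Z_1$.

We also need that {\it the preimage of $\mathcal Z_2$ in $\widetilde{\mathcal Z}$ is irreducible and maps onto $\mathcal Z_2$}. Indeed, $v_1$ is the midpoint of an edge of the HN polygon of any $C\in\mathcal Z_2$. Thus $C_1$ refines the HN filtration, by a stable subobject of the factor of class $2v_1$ or $2v_2$. The preimage therefore parametrizes filtered sheaves with three stable factors of prescribed primitive classes and with total determinant $\det V$. It is irreducible by (E2) and (E5).

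Now let $W$ be semistable of rank $k+1$ and determinant $\det V$. It has $c$ stable factors, each of degree $n/c$. Let $r(W)$ be the maximum of $\dim\Hom(W,W_0)$ over the stable bundles $W_0$ with the same slope as $W$. We call $W$ {\it regular} if $r(W)=1$, and {\it split} if it is a direct sum of pairwise non-isomorphic stable bundles. By (E3), split bundles are regular, and $\dim\End(W)=c$ for regular $W$.

Let $Q_W\subset\PP H^0(W)$ be the open set where $\Ext^1(W,W/\sigma\OO)=0$, and consider
\[ \kappa:Q_W\rmap\mathcal C,\qquad [\sigma]\mapsto W/\sigma\OO. \]
The kernel of a surjection $W\to C$ with $C\in\mathcal C$ is a trivial line bundle. Hence $Q_W$ is the open substack of surjections in the vector bundle $C\mapsto\Hom(W,C)$, defined over the open substack of $\mathcal C$ where $\Ext^1(W,C)=0$. It follows that $\kappa$ is smooth, and that {\it the pull-back along $\kappa$ of an irreducible stack over $\mathcal C$ is irreducible or empty}. The preimage of the stable locus is $F_W$. We put $Z_i(W)=\kappa^{-1}(\mathcal Z_i)$, and denote by $\varepsilon:Z_1(W)\to J$ the induced map.

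\begin{proposition}\label{topology}
\begin{enumerate}
\item[(i)] If $r(W)\leq2$, then $F_W$ is non-empty.
\item[(ii)] If $W$ is regular, then $Z_1(W)$ is non-empty, $\varepsilon$ is dominant, and $H^1(F_W)=0$.
\item[(iii)] If $W$ is split, the residue along $Z_1(W)$ embeds $H^2(F_W)$ into $\varepsilon^*H^1(J)\cong H^1(E)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) If $[\sigma]\notin Q_W$, then by (E1) a non-zero endomorphism of $W$ kills $\sigma$. Hence so does a non-zero map $W\to W_0$, with $W_0$ one of the finitely many stable factors of $W$. The map $W\to W_0\otimes\Hom(W,W_0)^\vee$ is onto, and its kernel is zero or semistable of positive slope. So it is onto on global sections. Thus the condition on $\sigma$ is that an arbitrary matrix with $n/c$ rows and $\dim\Hom(W,W_0)$ columns should have dependent columns. Since $n/c\geq2$, this is a proper closed condition when $r(W)\leq2$. Then $Q_W$ is non-empty, and so is $F_W$, because $\kappa$ is smooth and the stable locus is dense.

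(ii) For regular $W$, the same argument shows that the complement of $Q_W$ lies in finitely many linear subspaces of codimension $n/c\geq 2$. Hence the complement of $F_W$ in $\PP^{n-1}=\PP H^0(W)$ is the union of the closure $Z$ of $Z_1(W)$ and a closed set of codimension at least two.

By Proposition \ref{algebroid}(ii), $\pi$ has rank $n-c>0$ along $t(F_W)$. So $\Theta^*\pi$ is a non-zero regular $2$-form on $F_W$. Since $\PP^{n-1}$ has no such forms, $Z$ is non-empty. It is an irreducible hypersurface, and $\varepsilon$ is dominant because $\kappa$ is open. Removing a closed set of codimension two does not change $H^1$ or $H^2$, so Lemma \ref{hyper} gives $H^1(F_W)=0$.

(iii) We first check the last hypothesis of Lemma \ref{hyper}. Let $D\subset Z$ be a prime divisor. If $D$ meets the smooth open set $Z_1(W)$, there is nothing to prove.

Suppose that $D$ meets $Q_W$ but not $Z_1(W)$. Then $D$ is the closure of $Z_2(W)$. The variety $\widetilde Z=Q_W\times_{\mathcal C}\widetilde{\mathcal Z}$ is smooth and irreducible, and it is proper and birational over $Z\cap Q_W$. So it maps onto the normalization of $Z\cap Q_W$. The preimage of $Z_2(W)$ in $\widetilde Z$ is irreducible, hence so is its preimage in the normalization.

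Finally, suppose that $D$ does not meet $Q_W$. Then $n/c=2$, $c\geq 2$ and $D=\PP H^0(W')$, where $W=W_0\oplus W'$ with $W_0$ stable. Put $D'=\PP H^0(W_0)$. The blow-up of $\PP^{n-1}\setminus D'$ along $D$ is a line bundle over $D'\times D$, whose zero section is the exceptional divisor. The automorphisms of $W$ which rescale $W_0$ preserve $Z$ and rescale the fibers of this line bundle. So the strict transform of $Z$ is the restriction of the line bundle to an irreducible subvariety $B\subset D'\times D$, and its normalization is the pull-back of the line bundle to the normalization of $B$. This normal variety is proper and birational over $Z\setminus D'$, and the preimage of $D$ in it is the zero section, which is irreducible. We conclude as before.

It remains to see that $H^1_{\mathrm{ext}}(Z_1(W))=\varepsilon^*H^1(J)$. Let $C_x$, $x\in J$, be the family of direct sums of two stable sheaves which represents the points of $\mathcal Z_1$. The surjections $W\to C_x$ with $\Ext^1(W,C_x)=0$ form an open subset of a vector bundle over an open subset of $J$, and this set maps onto $Z_1(W)$. Hence $\dim H^1_{\mathrm{ext}}(Z_1(W))\leq2$. Since $\varepsilon^*$ is injective on $H^1(J)$, we are done.
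\end{proof}

\subsection{The van Est argument}
We now pass from the $s$-fibers to the algebroid. The fibers $F_W$ do not form a locally trivial family, and the following lemma deals with this.

\begin{lemma}\label{vanEst}
Let $f:X\to R$ be a smooth morphism of smooth irreducible varieties, and put $\mathcal H^i=R^if_*\Omega^*_{X/R}$. Assume that the fibers are non-empty outside a closed set of codimension at least $4$, and are non-empty and connected with $H^1=0$ outside a closed set of codimension at least $3$. Then $\mathcal H^0=\OO_R$ and $\mathcal H^1=0$. Moreover, a section of $\mathcal H^2$ is zero if its restriction to the general fiber is zero.
\end{lemma}

\begin{proof}
Let $K$ be the cone of $\OO_R\to Rf_*\Omega^*_{X/R}$. Locally it is a bounded \v Cech--De Rham complex of flat $\OO_R$-modules. Let $x$ be a point of the scheme $R$, of codimension $\ell$ and with residue field $\Bbbk$. Then $K_x\otimes^L\Bbbk$ computes the reduced De Rham cohomology of the fiber over $x$. By generic base change and the comparison theorem \cite{De}, this has the same dimensions as the reduced singular cohomology of the fiber over a general closed point of $\overline{\{x\}}$. So it lives in degrees $\geq2$ if $\ell\leq2$, in degrees $\geq0$ if $\ell=3$, and always in degrees $\geq-1$.

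By self-duality of the Koszul complex, $R\!\Hom(\Bbbk,K_x)=K_x\otimes^L\Bbbk[-\ell]$. This lives in degrees $\geq2$ if $\ell=0$, and in degrees $\geq3$ otherwise. On the other hand, if $H^i(K)$ is the lowest non-zero cohomology sheaf and $x$ is one of its associated points, then $\Ext^i(\Bbbk,K_x)\neq0$. Hence $H^i(K)=0$ for $i<2$, and $H^2(K)=\mathcal H^2$ is torsion free. The last assertion follows, again by generic base change.
\end{proof}

\begin{theorem}\label{coh}
We have $H^1_\pi(P)=0$, and there is an injective linear map
\[ \per:H^2_\pi(P)\rmap H^1(E,\C). \]
\end{theorem}

The vanishing of $H^1_\pi(P)$ is due to Hua and Polishchuk \cite{HP3}, by a different method. We will see in Theorem \ref{poisson} that $\per$ is also onto.

\begin{proof}
Let $R$ be the usual parameter space of semistable bundles $W$ of rank $k+1$ and determinant $\det V$, equipped with a projective frame of $H^0(W\otimes L)$, where $L$ is a fixed sufficiently positive line bundle \cite{LP}. It is a smooth irreducible variety, acted on by a projective linear group $G$, with good quotient $\PP^{c-1}$. In particular, $H^i(R,\OO)^G=H^i(\PP^{c-1},\OO)=0$ for $i>0$.

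Let $f:X\to R$ be the family of the varieties $F_W$; it is an open subset of a projective bundle. By Proposition \ref{algebroid}(ii), an automorphism of $W$ which fixes a point of $F_W$ is a scalar. So $t:X\to P^{ss}$ is the principal $G$-bundle of projective frames of $H^0(W_\phi\otimes L)$. By Proposition \ref{algebroid}(i), $\Theta$ identifies the Poisson complex of $P^{ss}$ with $(t_*\Omega^*_{X/R})^G$. Since $G$ is reductive, Theorem \ref{local} gives
\[ H^*_\pi(P)=H^*_\pi(P^{ss})=\mathbb H^*(X,\Omega^*_{X/R})^G. \]

By (E3), the local model for the family over $R$ is the space of $c\times c$ matrices, and the condition $r(W)\geq j$ corresponds to having an eigenspace of dimension at least $j$. This has codimension $j^2-1$. So the split bundles are dense in $R$, the non-regular ones have codimension at least $3$, and those with $r(W)\geq3$ have codimension at least $8$. By Proposition \ref{topology}, Lemma \ref{vanEst} applies to $f$. The invariant part of the Leray spectral sequence now shows that $H^1_\pi(P)=0$ and that $H^2_\pi(P)$ injects into $H^0(R,\mathcal H^2)$. Thus a Poisson cocycle $\alpha\in H^0(P,\wedge^2TP)$ is exact as soon as $\Theta^*\alpha$ is exact on $F_W$ for all split $W$.

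For split $W$, let $\per_W(\alpha)\in H^1(J)=H^1(E)$ be the residue of $[\Theta^*\alpha]$, as in Proposition \ref{topology}(iii). It vanishes only if $\Theta^*\alpha$ is exact on $F_W$. To finish the proof, we show that it does not depend on $W$.

Fix a point of $R$ at which the bundle is regular. By Proposition \ref{topology}(ii), we can choose two loops in the corresponding $Z_1(W)$ whose images form a basis of $H_1(J)$. The maps $\kappa$ are smooth, so the union of the $Z_1(W)$ is a smooth hypersurface which is submersive over $R$. Hence the two loops, and the boundaries of small tubes around them, move continuously to nearby fibers. The integrals of $\Theta^*\alpha$ over these $2$-cycles are holomorphic functions near the chosen point, and at split points they compute $\per_W(\alpha)$. So $\per_W(\alpha)$ extends holomorphically to the regular locus, and then to all of $R$ by Hartogs' theorem.

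This extension is $G$-invariant, so it is a function of the isomorphism class of $W$. The direct sums of $c$ stable bundles with total determinant $\det V$ form a family over the compact connected manifold $E^{c-1}$, on which our function must be constant. This family contains all split bundles.
\end{proof}

\section{Relations to deformations}

In this section we deduce the two deformation theorems. We will use the Heisenberg group $\Gamma$ generated by $x_i\mapsto x_{i+1}$ and $x_i\mapsto e(i/n)x_i$. It is finite, it acts irreducibly on $\C^n$, and it preserves \eqref{formula}. By Schur's lemma, the average over $\Gamma$ of any element of $\mathfrak{pgl}_n$ is zero.

\begin{lemma}\label{nonconstant}
The bivectors $\pi_\tau$ are non-zero, and the line $\C\pi_\tau$ is not constant as a function of $\tau\in\mathbb H$.
\end{lemma}

\begin{proof}
The first claim follows from $H^1_\pi(P)=0$. As $q\to0$, \eqref{formula} tends to a bracket $\{x_i,x_j\}=b_{ij}x_ix_j$ with $b_{i,i+1}=\frac{k+1}{n}-1\neq0$. This induces a non-zero bivector on $P$: otherwise we would have $b_{ij}=a_i-a_j$ for some constants $a_i$, and hence $\sum_ib_{i,i+1}=0$. The limit is invariant under the diagonal torus. If the line were constant, $\pi_\tau$ would be invariant too, contradicting $H^1_\pi(P)=0$.
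\end{proof}

\subsection{Poisson structures}
Let $\mathcal P_n\subset H^0(\PP^{n-1},\wedge^2T\PP^{n-1})$ be the scheme defined by $[\pi,\pi]=0$. By subsection \ref{brackets} and Proposition \ref{theta}, the structures of type $q_{n,k}$ form the image of the holomorphic map
\[ \Phi:PGL_n\times\C^*\times\mathbb H\rmap\mathcal P_n,\qquad (g,\lambda,\tau)\mapsto\lambda\,g_*\pi_\tau. \]

\begin{theorem}\label{poisson}
Let $0<k<n-1$ with $\gcd(n,k)=1$. At every structure $\pi$ of type $q_{n,k}$, the scheme $\mathcal P_n$ is smooth of dimension $n^2+1$, and $H^2_\pi(P)\cong H^1(E,\C)$. The structures of type $q_{n,k}$ form an open subset of $\mathcal P_n$ in the classical topology, and their Zariski closure is an irreducible component.
\end{theorem}

\begin{proof}
The Zariski tangent space at $\pi$ is the space of $2$-cocycles. By Theorem \ref{coh}, its dimension is
\[ n^2-1+\dim H^2_\pi(P)\leq n^2+1. \]
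We claim that the fibers of $\Phi$ are discrete. Let $(g_u,\lambda_u,\tau_u)$ be a holomorphic arc in a fiber, and put $\rho_u=\lambda_u\pi_{\tau_u}$. Differentiating gives $\dot\rho_u=L_{X_u}\rho_u$, where $X_u$ is the vector field on $P$ corresponding to $g_u^{-1}\dot g_u$. Averaging over $\Gamma$ gives $\dot\rho_u=0$. Then $X_u$ is a Poisson vector field, hence zero. So $g_u$ and $\rho_u$ are constant, and so are $\tau_u$ and $\lambda_u$, by Lemma \ref{nonconstant} and analytic continuation. This proves the claim.

The domain of $\Phi$ has dimension $n^2+1$, so $\mathcal P_n$ has dimension at least $n^2+1$ at $\pi$. Therefore it is smooth of this dimension there, and $\per$ is an isomorphism. A holomorphic map with discrete fibers between manifolds of the same dimension is open. Finally, the Zariski closure of the image of $\Phi$ is irreducible, because the domain is a connected manifold. As it contains a non-empty open set of smooth points, it is a component.
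\end{proof}

\subsection{Elliptic algebras}\label{alg}
For $a\in\Z/n$, put
\[ \theta_a(z)=e\Big(az+\frac{a}{2n}+\frac{a(a-n)}{2n}\tau\Big)\vartheta(nz+a\tau),\qquad
\vartheta(u)=\sum_{m\in\Z}(-1)^me(mu)\,q^{nm(m-1)/2}. \]
For $n\eta\notin\Z+\tau\Z$, the algebra $Q_{n,k}(\tau,\eta)$ has generators $x_i$, $i\in\Z/n$, and relations
\begin{equation}\label{relations}
\sum_{r\in\Z/n}C(j-i-r,kr)\,x_{j-r}x_{i+r}=0,\qquad C(a,b)=\frac{\theta_{a+b}(0)}{\theta_a(-\eta)\theta_b(\eta)}
\end{equation}
\cite{FO1,CKS}. Their span $\mathcal I(\tau,\eta)\subset\C^n\otimes\C^n$ is $\Gamma$-invariant. We will use the theorem of Chirvasitu, Kanda and Smith \cite{CKS} that, if $\eta$ is not a torsion point of $E$, then $Q_{n,k}(\tau,\eta)$ has the Hilbert series of the polynomial ring $S=\C[x_i]$.

Let $\mathcal Q_n$ be the variety of subspaces $\mathcal I\subset\C^n\otimes\C^n$ of dimension $\binom n2$ for which the quadratic algebra with relations $\mathcal I$ has dimension $\binom{n+2}{3}$ in degree three. It is locally closed in the Grassmannian, and it contains every quadratic algebra with the Hilbert series of $S$. Let $\Omega$ be the set of $(\tau,\eta)$ with $\mathcal I(\tau,\eta)\in\mathcal Q_n$. By the theorem just quoted, this is the set where the relations have their generic ranks in degrees two and three. So $\Omega$ is the complement of a proper analytic subset of $\mathbb H\times\C$, and it is connected.

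We first compute the semiclassical limit. Put $\hbar=2\pi\sqrt{-1}\,n\eta$.

\begin{lemma}\label{limit}
For fixed $\tau$ and small $\eta\neq0$ we have $(\tau,\eta)\in\Omega$, and $\mathcal I(\tau,\eta)$ has a basis, holomorphic in $(\tau,\hbar)$ also at $\hbar=0$, of the form
\[ x_ix_j-x_jx_i-\hbar\,\rho_{ij}+O(\hbar^2),\qquad 0\leq i<j<n, \]
where the image of $\rho_{ij}$ in $S$ is the bracket \eqref{formula}.
\end{lemma}

\begin{proof}
Take $0\leq a,b<n$, and put $u=a\tau-n\eta$ and $v=b\tau+n\eta$. Then
\[ C(a,b)=e((a-b)\eta)\,q^{ab/n}\,\frac{\vartheta(u+v)}{\vartheta(u)\vartheta(v)}. \]
By Kronecker's formula \cite{We}, the last quotient is, up to a non-zero factor depending only on $\tau$, equal to
\[ \frac{1}{1-e(u)}+\frac{1}{1-e(v)}-1+\sum_{l,m\geq1}q^{nlm}\big(e(lu+mv)-e(-lu-mv)\big). \]
Omitting this factor and expanding at $\hbar=0$, we find for $a,b\neq0$
\begin{align*}
C(a,b)&=\Sigma(a,b)+O(\hbar),\\
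C(0,b)&=\hbar^{-1}+\psi(b/n)+\Sigma(0,b)+O(\hbar),\\
C(a,0)&=-\hbar^{-1}+\psi(a/n)+\Sigma(a,0)+O(\hbar).
\end{align*}
So $\hbar$ times the relation \eqref{relations}, for $i<j$, has the stated form. For small $\hbar$ these relations are independent. They span $\mathcal I(\tau,\eta)$, whose dimension is at most its generic value $\binom n2$. The dimension in degree three of the algebra they define is upper semicontinuous, and it takes its generic value at $\hbar=0$. So it is constant near $\hbar=0$.
\end{proof}

\begin{theorem}\label{algebras}
Let $0<k<n-1$ with $\gcd(n,k)=1$. The algebras isomorphic to some $Q_{n,k}(\tau,\eta)$, $(\tau,\eta)\in\Omega$, are Zariski dense in an irreducible component of $\mathcal Q_n$, of dimension $n^2+1$. More precisely, for $\tau$ outside a discrete set and all sufficiently small $\eta\neq0$, the variety $\mathcal Q_n$ is smooth at $Q_{n,k}(\tau,\eta)$, and all nearby points belong to the family.
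\end{theorem}

\begin{proof}
Consider the graded Lie algebra $K$ of Hochschild cochains of weight zero on $S_1\oplus S_2\oplus S_3$, with the Gerstenhaber bracket:
\[ K^p=\bigoplus_{i_1,\ldots,i_p\geq1,\ \sum i_j\leq3}\Hom(S_{i_1}\otimes\cdots\otimes S_{i_p},S_{i_1+\cdots+i_p}),\qquad p=1,2,3. \]
It is finite dimensional. The associative products are the $m\in K^2$ with $[m,m]=0$. We write $h^p(m)$ for the dimensions of the cohomology of $[m,-]$. By Lemma \ref{limit}, the truncations of the algebras $Q_{n,k}(\tau,\eta)$ give a holomorphic family $m_\hbar=m_0+\hbar m_1+\cdots$, where $m_0$ is the product of $S$ and the antisymmetrization of $m_1$ is $\hat\pi_\tau$. We claim that
\begin{equation}\label{bounds}
h^1(m_\hbar)=1,\qquad h^2(m_\hbar)\leq2\qquad\text{for small }\hbar\neq0.
\end{equation}

The complex $(K,[m_0,-])$ is the quotient of the normalized weight zero Hochschild complex of $S$ by the cochains which vanish in total degrees $\leq3$. Filter this subcomplex by total degree. Since $S$ is Koszul, the piece of total degree $i$ has cohomology only in degree $i$, so the subcomplex has no cohomology in degrees $\leq3$. By the Hochschild--Kostant--Rosenberg theorem, the space $\hat C^p$ of $p$-vector fields on $\C^n$ with coefficients of degree $p$ therefore maps isomorphically to $H^p(K)$ for $p=1,2$, and injectively for $p=3$. This map respects brackets. In particular $\hat\pi_\tau$ is Poisson, and the first differential of the $\hbar$-adic spectral sequence of $[m_\hbar,-]$ is, up to normalization, $[\hat\pi_\tau,-]$. Hence, for small $\hbar\neq0$ and $p=1,2$, we have $h^p(m_\hbar)\leq\dim H^p(\hat C^*)$.

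Let $C^p=H^0(P,\wedge^pTP)$. Multiplication by the Euler vector field, which is a cocycle, gives an exact sequence of complexes
\[ 0\rmap C^{*-1}\rmap\hat C^*\rmap C^*\rmap0. \]
By Theorem \ref{coh}, we get $\dim H^1(\hat C^*)\leq1$ and $\dim H^2(\hat C^*)\leq2$. Since the grading is a derivation, \eqref{bounds} follows.

Near $m_\hbar$, the variety of associative products is a principal bundle over $\mathcal Q_n$ with group $GL(S_2)\times GL(S_3)$; the projection takes the kernel of $S_1\otimes S_1\to S_2$. Its tangent space lies in the space of $2$-cocycles, which has dimension $\dim K^1-h^1+h^2$. So the Zariski tangent space of $\mathcal Q_n$ at $\mathcal I(\tau,\eta)$ has dimension at most $n^2-h^1+h^2\leq n^2+1$.

Now consider the holomorphic map
\[ \Psi:PGL_n\times\Omega\rmap\mathcal Q_n,\qquad (g,\tau,\eta)\mapsto g\,\mathcal I(\tau,\eta). \]
By Lemma \ref{nonconstant}, $\hat\pi_\tau$ and $\partial_\tau\hat\pi_\tau$ are linearly independent for $\tau$ outside a discrete set. For such $\tau$ and small $\eta\neq0$, Lemma \ref{limit} shows that $(\tau,\eta)\mapsto\mathcal I(\tau,\eta)$ is an immersion. If $(X,\dot\tau,\dot\eta)$ lies in the kernel of $d\Psi$ at $(1,\tau,\eta)$, then averaging over $\Gamma$ gives $\dot\tau=\dot\eta=0$. Then $X$ is induced by a derivation of the algebra, and $X=0$ because $h^1=1$. Thus $\Psi$ is an immersion at this point, from a manifold of dimension $n^2+1$. By the bound on the tangent space, it is a local isomorphism. Since its domain is connected, we conclude as in Theorem \ref{poisson}.
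\end{proof}

\subsection{Particular cases}
For $(n,k)=(3,1)$, the component of Theorem \ref{poisson} is the ten dimensional space of all bivectors on $\PP^2$, and Theorem \ref{local} reduces to the familiar description of the Poisson cohomology by the complement of a smooth cubic. For $(n,k)=(4,1)$, it is the seventeen dimensional component of brackets whose Casimirs form a pencil of quadrics. The case $k=1$ with $n$ odd is that of \cite{PS}. The smallest cases with $n>4$ and no open leaf are $(n,k)=(6,1)$, $(8,1)$, $(8,3)$ and $(8,5)$.

\begin{remark}
Theorem \ref{poisson} holds for every elliptic curve, whereas the local statement in Theorem \ref{algebras} concerns general parameters only. We make no claim about further components of $\mathcal Q_n$ passing through special members of the family, for instance those for which $\eta$ has small finite order.
\end{remark}

\end{document}
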